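\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}

\newtheorem*{mainthm}{Main Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dom}{\operatorname{Dom}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\at}{\mathrm{attr}}
\newcommand{\rep}{\mathrm{rep}}

\begin{document}

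\title{Near parabolic renormalization in all degrees, finite or infinite}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ch\'eritat extended the invariant class of Inou and Shishikura to critical points of any finite degree $d$, and asked about $d=\infty$, the case of an asymptotic value. We construct classes invariant under near parabolic renormalization for all $d\in\{2,3,\ldots,\infty\}$, with a condition on the rotation number that does not depend on $d$. They capture the exponential family, the tangent family and all unicritical polynomials. We also prove that for $d=\infty$ no large relatively compact structure is invariant.
\end{abstract}

\maketitle
\tableofcontents

Notations: $\D$ is the unit disk, $B(z,r)$ is a Euclidean disk and $E(z)=e^{2\pi iz}$. For a germ $f(w)=e^{2\pi i\alpha}w+O(w^2)$ we take $\alpha=\alpha(f)\in\,]-1/2,1/2]$. The \emph{lift} of $f$ is the map $F$, defined on an upper half plane, such that $E\circ F=f\circ E$ and $F(z)=z+\alpha+o(1)$ as $\Im z\to+\infty$. The \emph{mirror image} of $f$ is $\bar f(w)=\ov{f(\bar w)}$.

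Conventions: $f_j\to f$ means that each compact subset of $\dom f$ is eventually contained in $\dom f_j$ and that the convergence is uniform on it. An equality involving an iterate includes the assertion that this iterate is defined.

\section{Introduction}

\subsection{Maps with one free singular value}

\begin{definition}
A \emph{seed} is a holomorphic map $g:U\to\C$, where $U\subset\C$ is open, connected and contains $0$, such that
\begin{itemize}
\item $g(0)=0$ and $|g'(0)|=1$,
\item $g$ is a covering over $\C\setminus\{0,1\}$,
\item the components of $g^{-1}(B(1,1/2))$ are simply connected.
\end{itemize}
\end{definition}

The last condition says that no preimage of $1$ is missing from $U$. On each of these components $g$ is equivalent either to $x\mapsto1+x^e$ with $e\ge1$, or to the universal covering of the punctured disk, in which case we put $e=\infty$. These numbers $e$ are the \emph{degrees} of $g$. If $Y\subset\C^*$ is a simply connected domain, it follows that every component of $g^{-1}(Y)$ is simply connected. It is mapped conformally onto $Y$ if $1\notin Y$. Otherwise it contains at most one preimage of $1$ and is mapped with one of the degrees of $g$.

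Given a non-empty set $D\subset\{2,3,\ldots,\infty\}$, a seed has \emph{type} $D$ if its degrees belong to $D\cup\{1\}$. The main case is $D=\{d\}$. For $|\lambda|=1$, the maps
\begin{equation}\label{eq:examples}
1-\Big(1-\frac{\lambda w}{d}\Big)^d,\qquad 1-e^{-\lambda w},\qquad \big(\tanh\sqrt{\lambda w}\,\big)^2
\end{equation}
are seeds of types $\{d\}$, $\{\infty\}$ and $\{\infty\}$, the last one after removing its poles. Up to affine conjugacy, the first two are all the maps $z^d+c$ and $e^z+\kappa$ with an indifferent fixed point, and the third is $\lambda(\tan\sqrt z)^2$.

\subsection{Parabolic points and universality}

Let $f(w)=w+a_2w^2+\cdots$ with $a_2\ne0$. We denote by $\Phi_\at$ its extended attracting Fatou coordinate, by $\Psi_\rep$ its extended inverse repelling Fatou coordinate, and by $h=\Phi_\at\circ\Psi_\rep$ its horn map. The upper parabolic renormalization $\cR_0f$ is defined by $\cR_0f\circ E=E\circ h$ on the component of $\dom h$ containing an upper half plane, and by $\cR_0f(0)=0$. When $1$ is in the parabolic basin we normalize by $\Phi_\at(1)=0$ and $h(z)=z+o(1)$ at the upper end.

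Following \cite{Che}, we say that $f_2$ has \emph{at least the structure} of $f_1$ if $f_1=f_2\circ\phi$ for some univalent map $\phi:\dom f_1\to\dom f_2$ fixing $0$. The next statement combines a theorem of Fatou with the universality theorem of Shishikura \cite{S2} and Lanford--Yampolsky \cite{LY}.

\begin{theorem}[see {\cite[\S1.5, \S2.2]{Che}}]\label{thm:univ}
There are holomorphic maps $\cH_d:\D\to\C$, for $d\in\{2,\ldots,\infty\}$, with the following properties.
\begin{enumerate}
\item $\cH_d$ vanishes only at $0$, $\cH_d'(0)\neq0$, and $\cH_d$ is a covering over $\C\setminus\{0,1\}$. Its degrees over $1$ belong to $\{1,d\}$, and $d$ occurs.
\item If $g$ is a non-linear seed with $g'(0)=1$, then $g''(0)\ne0$, the point $1$ is in the immediate parabolic basin, and $\cR_0g=\cH_d\circ\phi^{-1}$ for some $d$ and some univalent $\phi:\D\to\C$ fixing $0$.
\item $\cH_d\to\cH_\infty$ as $d\to\infty$.
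\end{enumerate}
\end{theorem}

In (2), every immediate basin contains a singular value and only $1$ is available, so there is one petal and the universality theorem applies. For (3), recall that $\cH_d$ is the projected horn map of $\tan^2\big(d\arctan(\sqrt z/d)\big)$, with real Fatou coordinates. These maps tend to $\tan^2\sqrt z$, and horn maps depend continuously on the map \cite[\S3.5]{Che}.

For $0<r\le1$, let $\cF_{d,r}$ be the class of maps $f=\cH_d\circ\phi^{-1}$, where $\phi$ is univalent on $B(0,r)$, $\phi(0)=0$ and $|f'(0)|=1$. Put $\cF_{D,r}=\bigcup_{d\in D}\cF_{d,r}$. The maps of $\cF_{d,1}$ have the full structure, and they are non-linear seeds of type $\{d\}$.

\subsection{Earlier invariant classes}

When $\alpha=\alpha(f)$ is small and non-zero, $\cR_0$ is replaced by the \emph{near parabolic renormalization} $\cR f$. This is a return map near the fixed point, with rotation number $-1/|\alpha|$ modulo $1$. Its definition is recalled in Section~\ref{sec:toolkit}. It does not preserve the full structure, and the problem is to iterate it without losing control.

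Inou and Shishikura \cite{IS} solved this problem for $d=2$, and Yang \cite{Y} for $d=3$. The main theorem of Ch\'eritat \cite{Che} covers each finite $d$: there are $r<r'<1$ such that the parabolic renormalization of any map of $\cF_{d,r}$ tangent to the identity has a restriction in $\cF_{d,r'}$. Invariance under $\cR$ then follows by perturbation, for $|\alpha|$ below a threshold that depends on $d$. In \cite[\S1.7]{Che} he asks whether this extends to $d=\infty$. He expects that a compact piece of the structure will not do, and reports that adding a whole tract does not give an invariant class either.

Later work goes in other directions. Kapiamba \cite{K} treats multipliers close to other roots of unity. Ch\'eritat and Roesch \cite{CR} give classes with several critical points that are invariant under parabolic renormalization. Dudko and Lyubich \cite{DL} prove a priori bounds for quadratic polynomials with arbitrary rotation number, and Dudko, Luo and Zhang \cite{DLZ} extend them to polynomials of Zakeri type and fixed degree. To our knowledge, neither the case of an asymptotic value nor uniformity in $d$ has been obtained.

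\subsection{Main Theorem}

\begin{mainthm}
For every $r<1$ close enough to $1$ there exists $\alpha_*>0$ with the following property. For every non-empty $D\subset\{2,3,\ldots,\infty\}$ there is a class of maps $\cA_D$ such that:
\begin{enumerate}
\item $\cA_D$ contains $\cF_{D,1}$, and every map of $\cA_D$ has a restriction in $\cF_{D,r}$;
\item if $f\in\cA_D$ and $0<|\alpha(f)|\le\alpha_*$, then the germ $\cR f$ is defined and extends to a map of $\cA_D$;
\item the same conclusion holds for every non-linear seed $f$ of type $D$ with $0<|\alpha(f)|\le\alpha_*$.
\end{enumerate}
\end{mainthm}

The constant $\alpha_*$ depends neither on $D$ nor on the seed. Recall that an irrational number has \emph{type $\geq N$} if all the entries of its modified continued fraction have modulus at least $N$. The successive rotation numbers then satisfy $|\alpha_n|\le1/(N-1/2)$.

\begin{corollary}
For every $r<1$ there exists $N$ such that every non-linear seed whose rotation number has type $\ge N$ is infinitely near parabolic renormalizable. If the seed has type $\{d\}$, with $2\le d\le\infty$, all its renormalizations have a restriction in $\cF_{d,r}$. In particular, a single $N$ works for all the maps \eqref{eq:examples}.
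\end{corollary}

The class $\cA_D$ is not defined by a structure alone. The next theorem confirms the expectation of \cite{Che}: the main theorem of that article cannot hold for $d=\infty$ with a large structure, and its structures cannot be chosen large and independent of $d$.

\begin{theorem}\label{thm:neg}
There exists $r_1<1$ with the following property. Let $V$ be a domain with $B(0,r_1)\subset V\Subset\D$. Assume that $d=\infty$, or that $d$ is finite and large enough in terms of $V$. Let $f=\cH_d|_V\circ\phi^{-1}$, where $\phi$ is linear and $f'(0)=1$. Then no normalization of $\cR_0f$ has at least the structure of $\cH_d|_V$.
\end{theorem}

\noindent\textbf{Remark.} For finite $d$ our class is smaller than Ch\'eritat's, and we neither use nor recover his main theorem. We obtain invariance and a priori bounds, but no contraction. In particular we leave open his question whether the renormalizations of the exponential and tangent families have a common limit. The constant $\alpha_*$ comes from a compactness argument and is not explicit.

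\section{Proof}

\subsection{Outline}

A renormalization of a seed $g$ is an iterate of $g$ read in a coordinate $\chi$, made of successive Fatou coordinates. We keep $g$ and $\chi$ as part of the data, and call $\chi$ a chart. Inverse branches can then be taken in the plane of $g$, where they always exist, however deep they go into a tract.

\begin{enumerate}
\item A chart is univalent on a large disk, which meets the relevant part of the singular orbit only at the integers. By the theorems of Schottky and Koebe, pull-backs of bounded paths stay in the chart. Hence limits of maps with larger and larger charts are seeds.
\item A chart for $f$, composed with a perturbed Fatou coordinate, is a chart for $\cR f$. The point is to exclude unexpected visits of orbits to the new chart.
\end{enumerate}
Theorem~\ref{thm:univ} then identifies the limits, and the Main Theorem follows by contradiction.

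Reading renormalizations as iterates of the initial map is standard in applications of \cite{IS}, see \cite{BC,Chera}. Controlling inverse branches of these iterates is the usual route to complex bounds, see for instance \cite{Yam}.

\subsection{Charts}

Let $\eta>0$ be a constant. It will be fixed in Proposition~\ref{prop:fatou}, and Section~\ref{sec:step1} is valid for any value of it. For a positive multiple $M$ of $4$, put
\[S=\{|\Re z|<M,\ \Im z>-M\},\qquad S^+=\{z\in S\mid\Im z>\eta\}.\]

\begin{definition}
Let $f$ be a germ whose lift $F$ is holomorphic on $\{\Im z>\eta\}$ and satisfies $|F(z)-z|<1$ there. A \emph{chart of size $M$} for $f$ in a seed $g$ is a holomorphic map $\chi:S\to\C^*$, together with integers $p,q,t$, such that:
\begin{enumerate}
\item[(C1)] $\chi$ is injective, $p\ne0$, $q\ge10M|p|$, $0\le t\le q$ and $\chi(0)=g^t(1)$.
\item[(C2)] $g^{lp}(\chi(z))=\chi(z+l)$ whenever $l\in\Z$, $lp\ge0$ and $z,z+l\in S$.
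\item[(C3)] Let $z\in S^+$, $z'\in S$ and $0\le i\le q$. Then $g^i(\chi(z))$ is defined, and it equals $\chi(z')$ if and only if, for some $l\in\Z$,
\[(i,z')=(lp,\,z+l)\quad\text{or}\quad(i,z')=(q+lp,\,F(z)+l).\]
\item[(C4)] Let $m=q-M|p|/2$. For $0\le i<m$, the point $g^i(1)$ does not belong to $\chi(S\setminus\Z)$, and it differs from $1$ if $i>0$.
\end{enumerate}
\end{definition}

If $(\chi,p,q,t)$ is a chart for $f$ in $g$, then $(\ov{\chi(-\bar z)},-p,q,t)$ is a chart for $\bar f$ in $\bar g$.

\subsection{Step 1: limits of maps with large charts are seeds}\label{sec:step1}

\begin{proposition}\label{prop:limit}
Let germs $f_j$ converge uniformly near $0$ to a germ $f$ with $|f'(0)|=1$. Assume that either
\begin{enumerate}
\item[(i)] $f_j$ is the germ of a seed $g_j$, or
\item[(ii)] $f_j$ has a chart $\chi_j$ of size $M_j$ in a seed $g_j$, and $M_j\to\infty$.
\end{enumerate}
Then $f$ is the germ of a seed $\wh f:U\to\C$ with the following properties, where $U'=\wh f^{-1}(\C\setminus\{0,1\})$.
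\begin{enumerate}
\item On each compact connected subset of $U$ containing $0$, the germs $f_j$ have holomorphic continuations for $j$ large, which converge to $\wh f$. In case (i) they are given by $g_j$.
\item Every degree $e\ge2$ of $\wh f$ is a limit of degrees of the $g_j$. If $\wh f(c)=1$ with local degree $e$, there are univalent maps $\xi_j\to\xi$ on a fixed disk about $0$, with $\xi(0)=c$ and $f_j(\xi_j(x))=1+x^e$.
\item In case (ii), on each compact subset of $E^{-1}(U')$ the lifts $F_j$ have convergent continuations, and $g_j^{q_j}\circ\chi_j=\chi_j\circ F_j$ there for $j$ large.
\item In case (i), if $\wh f$ is linear then so is $g_j$ for $j$ large.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\pi:\D\to\C\setminus\{0,1\}$ be a universal covering with $\pi(0)$ very close to $0$. Write $\pi=E\circ\wt\pi$, where $\wt\pi:\D\to\C\setminus\Z$ is holomorphic.

\medskip\noindent\textsf{Continuation of the inverse.} We claim that for each $\rho<1$ and $j$ large, the germ $f_j^{-1}\circ\pi$ at $0$ continues to a map $u_j:B(0,\rho)\to\C^*$, that these maps are uniformly bounded, and that
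\begin{equation}\label{eq:single}
u_j(s)=u_j(s')\implies\pi(s)=\pi(s').
\end{equation}
Fix $\rho<\rho'<1$.

In case (i), $u_j$ exists on $\D$ by the covering property, and $g_j\circ u_j=\pi$ gives \eqref{eq:single}. Since $\pi(B(0,\rho'))$ avoids a neighborhood of $0$, the sets $u_j(B(0,\rho'))$ avoid a fixed neighborhood of $0$. As $u_j(0)$ converges, Montel's theorem gives the bound.

In case (ii) we drop the index $j$ from $g,\chi,M,p,q,m$. Let $l_0=\pm M/2$ have the sign of $p$. By (C3),
\begin{equation}\label{eq:short}
g^m(\chi(z))=\chi(F_j(z)-l_0)\qquad\text{for }z\in S^+,\ |\Re z|<M/2-1.
\end{equation}
For $j$ large, $\wt\pi-l_0$ maps $B(0,\rho')$ into $S\setminus\Z$. By (C4), the map $\chi\circ(\wt\pi-l_0)$ omits $0$ and the points $g^i(1)$, $i<m$. We can therefore lift it $m$ times by $g$. We get $y_j:B(0,\rho')\to\C$ with
\[g^m\circ y_j=\chi\circ(\wt\pi-l_0),\qquad y_j=\chi\circ F_j^{-1}\circ\wt\pi\ \text{ near }0.\]
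Choose $z_1$ on the imaginary axis, with $\Im z_1>\eta$ and $\Im z_1>1+\sup_{B(0,\rho')}\Im\wt\pi$, and let $z_2=z_1+1$. By \eqref{eq:short} and the injectivity of $\chi$, the map $y_j$ omits $\chi(z_1)$ and $\chi(z_2)$.

Let $N_j$ be the affine map such that $N_j\circ\chi(z)=z+O(z^2)$. Since $\chi$ is univalent on $B(0,M)$ and $M\to\infty$, Koebe's theorems show that $N_j\circ\chi\to\id$, and that the image of $B(0,M)$ under $N_j\circ\chi$ contains $B(0,M/4)$. The maps $N_j\circ y_j$ omit two points that tend to $z_1$ and $z_2$, and their values at $0$ converge. By Schottky's theorem they are uniformly bounded on $B(0,\rho)$. Hence $\wt u_j=\chi^{-1}\circ y_j$ is defined and uniformly bounded on $B(0,\rho)$ for $j$ large. We put $u_j=E\circ\wt u_j$.

Suppose that $\wt u_j(s')=\wt u_j(s)+l$ with $l\in\Z$. Then $l$ is bounded, and we may assume $lp\ge0$. By (C2), $y_j(s')=g^{lp}(y_j(s))$. Applying $g^m$, and (C2) again, we obtain
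\begin{equation}\label{eq:shift}
\wt\pi(s')=\wt\pi(s)+l.
\end{equation}
This proves \eqref{eq:single} and the claim.

\medskip\noindent\textsf{The limit covering.} By Vitali's theorem, $u_j$ converges to a non-constant map $u:\D\to\C^*$. If $u(s)=u(s')$, Hurwitz's theorem gives $s_j\to s'$ with $u_j(s_j)=u_j(s)$. By \eqref{eq:single} the points $s_j$ lie in one fiber of $\pi$, so $s_j=s'$ for $j$ large. Thus
\begin{equation}\label{eq:stable}
u(s)=u(s')\iff u_j(s)=u_j(s')\text{ for all large }j.
\end{equation}
In particular $u$ is locally injective, and $\wh f\circ u=\pi$ defines a holomorphic map on $U'=u(\D)$. Over a disk contained in $\C\setminus\{0,1\}$, two branches of $u\circ\pi^{-1}$ are equal or have disjoint images. So $\wh f:U'\to\C\setminus\{0,1\}$ is a covering. It agrees with $f$ on a punctured neighborhood of $0$, and we add $0$ to its domain.

Each compact subset of $U'$ is eventually contained in $u_j(B(0,\rho))$ for some fixed $\rho$. There the relation $f_j\circ u_j=\pi$ defines the continuation of $f_j$, which tends to $\wh f$.

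In case (ii), the relation $F_j\circ\wt u_j=\wt\pi$ likewise defines the continuation of $F_j$, by \eqref{eq:shift}. The limit of $\wt u_j$ maps $\D$ onto $E^{-1}(U')$, because a small loop around $0$ adds $1$ to it. Applying $g^{l_0p}$ to the equation $g^m\circ\chi\circ\wt u_j=\chi\circ(\wt\pi-l_0)$ gives (3).

\medskip\noindent\textsf{Preimages of $1$.} Let $B=B(1,1/2)$, and let $V$ be a component of $\wh f^{-1}(B\setminus\{1\})$, of degree $e\le\infty$. Take $s$ with $u(s)\in V$ and $|\pi(s)-1|=1/4$. In case (i), let $V_j$ be the component of $g_j^{-1}(B)$ containing $u_j(s)$. In case (ii), let $\wt B$ be the component of $E^{-1}(B)$ containing $\wt\pi(s)$, and let $V_j$ be the component of $g^{-m}(\chi(\wt B-l_0))$ containing $y_j(s)$. Denote by $e_j$ the degree on $V_j$.

The set $V_j$ is simply connected, and $e_j$ is $1$ or a degree of $g_j$. In case (ii) this is seen by pulling back one step at a time. By (C4), an intermediate pull-back can contain $1$ only as its unique point above the integer of $\wt B-l_0$. This happens at most once, since $1$ has no period less than $m$. All the other steps are conformal.

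By \eqref{eq:stable}, and \eqref{eq:shift} in case (ii), for each fixed $k$ and $j$ large, the circle $|w-1|=1/4$ run $k$ times lifts to a closed curve in $V$ if and only if it does so in $V_j$. Hence $e_j\to e$.

Assume $e<\infty$, so that $e_j=e$ for $j$ large. Parametrize $V_j$ conformally by $\zeta_j$, in such a way that $\zeta_j(x)$ lies above $1+x^e$. In case (i) put $\xi_j=\zeta_j$. In case (ii) the curve $\zeta_j(\{|x|^e=1/4\})$ lies in $\chi(S)$ for $j$ large. So does its inside, since $\chi(S)$ is simply connected, and we put $\xi_j=E\circ\chi^{-1}\circ\zeta_j$ on $\{|x|^e\le1/4\}$.

After a rotation of $x$ by a root of unity, $\xi_j$ converges on the circle $|x|^e=1/4$ to a parametrization $\xi$ of $V$. By the maximum principle it converges inside. So $\xi$ extends univalently to $0$, and the $\xi_j$ are univalent on a fixed disk. We add $\xi(0)$ to the domain of $\wh f$. Doing this for all $V$ of finite degree yields a seed, and proves (1) and (2).

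Finally, suppose in case (i) that $\wh f$ is linear. By \eqref{eq:stable}, both generators of the fundamental group of $\C\setminus\{0,1\}$ lift to closed curves by $g_j$, for $j$ large. Then $g_j^{-1}$ is an injective entire function fixing $0$, so it is linear.
\end{proof}

The set $U'$ consists of all the values of the continuations of $f^{-1}$ along paths in $\C\setminus\{0,1\}$. Therefore, if $f$ is the germ of a map of $\cF_{d,r}$ or of its mirror image, then $\wh f$ extends this map, and is equal to it if $r=1$.

\subsection{Toolkit: perturbed Fatou coordinates}\label{sec:toolkit}

Given $r_0<1$, let $\cG$ consist of the non-linear seeds, the maps of $\cF_{d,r_0}$ for all $d\le\infty$, and the mirror images of these maps.

\begin{lemma}\label{lem:compact}
If $r_0$ is close enough to $1$, every sequence in $\cG$ with $\alpha(f_j)\to0$ has a subsequence converging to a map $f$ such that $f'(0)=1$, $f''(0)\ne0$ and $1$ is in the parabolic basin.
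\end{lemma}

\begin{proof}
The inverse branch of a seed fixing $0$ is univalent on $\D$, so the germs of seeds form a normal family on $B(0,1/4)$. For seeds, the lemma follows from Proposition~\ref{prop:limit} and Theorem~\ref{thm:univ}.

The class $\bigcup_d\cF_{d,r}$ is sequentially compact, by Koebe's theorem and Theorem~\ref{thm:univ}(3). As $r\to1$, its maps accumulate only on $\bigcup_d\cF_{d,1}$. Among maps tangent to the identity, the last two properties in the statement are open, and they hold in $\cF_{d,1}$. So they hold in $\bigcup_d\cF_{d,r_0}$ for $r_0$ close to $1$.
\end{proof}

We fix such an $r_0$. The rest of this section is classical; compare \cite{S1,S2,BC,Chera}. We give the argument to show that the constants are uniform on $\cG$. It rests on the following result.

\begin{lemma}[Shishikura {\cite[Appendix A.2]{S1}}]\label{lem:shi}
Let $b_1+2<b_2$ be real, and $Q=\{|\arg(u-b_1)|<2\pi/3,\ |\arg(b_2-u)|<2\pi/3\}$. Let $A$ be holomorphic on $Q$, with $|A-\id-1|\le1/4$ and $|A'-1|\le1/4$. Then there is a univalent $\Phi:Q\to\C$ such that $\Phi\circ A=\Phi+1$ where both sides are defined. There are universal constants $C_1,R_1$ such that
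\[\Big|\Phi'(u)-\frac1{A(u)-u}\Big|\le C_1\big(\rho^{-2}+|A'(u)-1|\big)\qquad\text{if }\rho=\operatorname{dist}(u,\partial Q)\ge R_1.\]
\end{lemma}

For $\alpha>0$, let $a$ be the integer such that $\alpha_1=a-1/\alpha\in\,]-1/2,1/2]$, and let $\delta(Z)=\min(|Z|,|Z-1/\alpha|,1/\alpha)$.

\begin{proposition}\label{prop:fatou}
There are positive constants $K$, $\eta_0<\eta$ and $\alpha_0$ such that the following holds for every $f\in\cG$ with $0<\alpha=\alpha(f)\le\alpha_0$. The map $f$ is injective on $B(0,2e^{-2\pi\eta_0})$ and sends it into $B(0,1/2)$. Its lift $F$ is injective on $\{\Im z\ge\eta_0\}$, where $|F-\id|<1$. Put
\[\Sigma=\{K<\Re Z<1/\alpha-K,\ \Im Z>-1/\alpha\},\qquad W=\{|\Re z|\le K,\ \Im z>\eta_0\}.\]
There is a holomorphic map $\psi:\Sigma\to W$, and a holomorphic map $F_1$ on $\{\Im Z>\eta\}$ commuting with $Z\mapsto Z+1$, with $|F_1-\id|<1$ and $F_1(Z)=Z+\alpha_1+o(1)$, such that:
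\begin{enumerate}
\item[(a)] $\Psi=E\circ\psi$ is injective and $|\Psi(Z)|\le K/\delta(Z)$. We have $\psi(Z+1)=F(\psi(Z))$ when $Z,Z+1\in\Sigma$, and $\Psi(k)=f^k(1)$ for the integers $k\in\Sigma$.
\item[(b)] If $\Im Z>\eta$ and $K+1<\Re Z<1/(2\alpha)$, the points $x_k=F^k(\psi(Z))$, $0\le k\le a+1$, belong to $W$. Moreover
\[x_k=\begin{cases}\psi(Z+k)&\text{if }Z+k\in\Sigma,\\ \psi(F_1(Z)+k-a)+1&\text{if }F_1(Z)+k-a\in\Sigma.\end{cases}\]
\item[(c)] If $f_j\to f$ as in Lemma~\ref{lem:compact}, with $\alpha(f_j)>0$, then the corresponding maps $Z\mapsto F_1(Z-\alpha_1)$ converge on an upper half plane to the normalized horn map of $f$.
\end{enumerate}
\end{proposition}

The germ whose lift is $F_1$ is the near parabolic renormalization $\cR f$. For $\alpha(f)<0$ we put $\cR f=\cR\bar f$.

\begin{proof}
All constants are uniform for $f\in\cG$ with $\alpha$ small. By Lemma~\ref{lem:compact}, on a fixed disk we have $f(w)=w+w(w-\sigma)\kappa(w)$, where $|\kappa|$ and $|\sigma|/\alpha$ are bounded away from $0$ and $\infty$. The existence of $\eta_0$ follows. Put
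\[\tau(u)=\frac{\sigma}{1-e^{-2\pi i\alpha u}},\qquad v(w)=\frac1{2\pi i\alpha}\log\Big(1-\frac{\sigma\kappa(w)}{1+w\kappa(w)}\Big).\]
The function $v$ is bounded on a fixed disk and $v(0)=1$. The map $A(u)=u+v(\tau(u))$ satisfies $f\circ\tau=\tau\circ A$.

Take $b_1=b$ and $b_2=1/\alpha-b$ in Lemma~\ref{lem:shi}, where $b$ is a large constant. On $Q$ we have $\tau=O(1/\delta)$ and $\tau'=O(|\tau|^2+\alpha|\tau|)$. Moreover $\tau=O(\alpha e^{-2\pi\alpha\Im u})$ for $\Im u\ge1/\alpha$. So the lemma applies, and $|\tau|<e^{-2\pi\eta_0}$ on $Q$. Let
\[Q'=\{|\arg(u-2b)|<7\pi/12,\ |\arg(1/\alpha-2b-u)|<7\pi/12,\ \Im u>-2/\alpha\}.\]
By Lemma~\ref{lem:compact}, $f^{k_*}(1)=\tau(u_*)$ for some bounded $k_*$ and some bounded $u_*\in Q'$. We normalize $\Phi$ by $\Phi(u_*)=k_*$.

\medskip\noindent\textsf{Estimate of $\Phi$.} On $Q'$, the distance $\rho$ to $\partial Q$ is at least a constant times $\min(|u|,|u-1/\alpha|)$, and
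\[\Phi'=1-v'(0)\tau+O(\rho^{-2}+|\tau|^2+\alpha|\tau|).\]
The error term has a bounded integral along the real segment of $Q'$, and along the segments of $Q'$ issued from it at an angle at most $\pi/12$ with the vertical. A primitive of $\tau$ is $\frac{\sigma}{2\pi i\alpha}L$, where $L(u)=\log\big((1-e^{2\pi i\alpha u})/\alpha\big)$, with the principal branch for $\Im u>0$. On $Q'$ we have $L=\log\delta+O(1)$. Hence $\Phi(u)=u+cL(u)+O(1)$ for a bounded constant $c$. In particular
\begin{align}
|\Phi(u)-u|&=O(\log\delta(u))&&\text{for }u\in Q',\label{eq:log}\\
\Phi(u)-\Phi(u-1/\alpha)&=1/\alpha+O(1)&&\text{for }u,\ u-1/\alpha\in Q'.\label{eq:period}
\end{align}
The error in \eqref{eq:period} tends to $0$ as $\Im u\to+\infty$, because $\Phi'\to1$.

\medskip\noindent\textsf{The map $\psi$.} Choose $K$ large, then $\eta_1$ much larger than $K$. Let $\Sigma'=\{|\Re Z-1/\alpha|<K+5,\ \Im Z>\eta_1\}$. For $Z\in\Sigma\cup\Sigma'$ the closed disk of center $Z$ and radius $\delta(Z)/5$ lies in $Q'$. For $Z\in\Sigma'$ so does its translate by $-1/\alpha$. By \eqref{eq:log} and Rouch\'e's theorem, $\Theta(Z)=\Phi^{-1}(Z)$ exists and lies in this disk.

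We have $\tau=E\circ\Lambda$, where $\Lambda(u)=\alpha u-L(u)/(2\pi i)+c'$ for a bounded constant $c'$. The function $\Re\Lambda$ is bounded on these disks, $F\circ\Lambda=\Lambda\circ A$, and $\Lambda(u)=\Lambda(u-1/\alpha)+1$ for $\Im u>0$. Define $\psi=\Lambda\circ\Theta$ on $\Sigma\cup\Sigma'$.

If $Z\neq Z'$ in $\Sigma$ had the same image by $\Psi$, we would have $\Theta(Z)-\Theta(Z')=\pm1/\alpha$. This contradicts \eqref{eq:period} for $K$ large. The other assertions of (a) follow from the construction.

\medskip\noindent\textsf{The map $F_1$.} On $\Sigma'$ put $F_1(Z)=\Phi(\Theta(Z)-1/\alpha)+a$. This map commutes with $Z\mapsto Z+1$, so it extends to $\{\Im Z>\eta_1\}$. By \eqref{eq:period} and the Schwarz lemma,
\begin{equation}\label{eq:decay}
F_1(Z)-Z-\alpha_1=O(e^{-2\pi(\Im Z-\eta_1)}).
\end{equation}
We choose $\eta>\max(\eta_0,\eta_1)$ so that $|F_1-\id|<1$ for $\Im Z>\eta$. If $Z\in\Sigma'$ and $F_1(Z)-a\in\Sigma$, then $\psi(Z)=\psi(F_1(Z)-a)+1$. This gives (b): we have $x_k=\psi(Z+k)$ as long as $Z+k\in\Sigma\cup\Sigma'$, and $F_1(Z)+k-a$ enters $\Sigma$ before $Z+k$ leaves $\Sigma'$.

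In the situation of (c), $\tau(u)\to-1/(a_2u)$. By \eqref{eq:log}, the maps $\Phi(u)$ and $\Phi^+(u)=\Phi(u+1/\alpha)-1/\alpha$ are locally bounded, on a right and on a left sector respectively. Their limits are attracting and repelling Fatou coordinates of $f$, and the first is normalized by $\Phi_\at(1)=0$. Now $F_1(Z-\alpha_1)=\Phi\circ(\Phi^+)^{-1}(Z)$, and \eqref{eq:decay} fixes the normalization of the limit at the upper end.
\end{proof}

\subsection{Step 2: renormalizing a chart}

\begin{proposition}\label{prop:chart}
Let $f_j\to f$ be as in Lemma~\ref{lem:compact}. Let $M_j\to\infty$ be multiples of $4$, and assume $0<\alpha(f_j)\le1/(20M_j)$. Suppose that either every $f_j$ is a seed $g_j$, or every $f_j$ has a chart of size $M_j$ in a seed $g_j$. Then, for $j$ large, $\cR f_j$ has a chart of size $M_j$ in $g_j$.
\end{proposition}

We fix a large $j$ and drop it from the notation. If $f_j$ is a seed we use $\chi=E$, $p=t=0$ and $q=1$. Then (C2) and (C3) hold, and so does (C1) except for the injectivity of $\chi$ and the condition $p\ne0$.

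After adding a bounded integer to $\psi$, and translating $W$ accordingly, we have
\begin{align}
g^q\circ\chi&=\chi\circ F&&\text{on }W,\label{eq:rel}\\
g^{t+kq}(1)&=\chi(\psi(k))&&\text{for the integers }k\in\Sigma.\label{eq:orbit}
\end{align}
This is clear for seeds. Otherwise, \eqref{eq:rel} follows from (C3) above height $\eta$, and from Proposition~\ref{prop:limit}(3) below it. For \eqref{eq:orbit}, let $k_1$ be the first integer in $\Sigma$. The orbit of $1$ under the limit map $f$ lies in $U'$. So Proposition~\ref{prop:limit}(3), applied $k_1$ times from $z=0$, gives $g^{t+k_1q}(1)=\chi(z')$ with $z'$ bounded and $E(z')=\Psi(k_1)$. We shift $\psi$ so that $\psi(k_1)=z'$, and conclude by \eqref{eq:rel}.

Note that $W\subset S$ for $j$ large, and that by Proposition~\ref{prop:fatou}(a),
\begin{equation}\label{eq:top}
\psi(Z)\in S^+\qquad\text{if }Z\in\Sigma\text{ and }M/4\le\Re Z\le3M.
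\end{equation}

Condition (C3) concerns only orbits starting in $S^+$. To control the visits of other orbits to $\chi(S^+)$, we apply it starting from the visited point.

\begin{lemma}[visits]\label{lem:visits}
Let $x_0,\ldots,x_n$ be an orbit of $F$ in $W$. Suppose that $g^i(\chi(x_0))=\chi(y)$, with $y\in S^+$ and $0\le i\le nq$. Then $y=x_k+l$ and $i=kq+lp$ for some $0\le k\le n$ and $l\in\Z$.
\end{lemma}

\begin{proof}
Let $k=\lceil i/q\rceil$. By \eqref{eq:rel}, $g^{kq-i}(\chi(y))=\chi(x_k)$. By (C3), the pair $(kq-i,x_k)$ equals $(lp,y+l)$ or $(q+lp,F(y)+l)$ for some $l$. In the first case $y=x_k-l$ and $i=kq-lp$.

In the second case $|l|\le2M+1$, so $q+lp>0$ and $k\ge1$. Then $F(y+l)=F(x_{k-1})$. Since $F$ is injective, $y=x_{k-1}-l$, and $i=(k-1)q-lp$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:chart}]
Let $S_1=S+2M$, which is contained in $\Sigma$. Define
\[\chi_1(z)=\chi(\psi(z+2M)),\qquad p_1=q,\qquad q_1=aq-p,\qquad t_1=t+2Mq.\]
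We check the four conditions for $\chi_1$ and $F_1$, using the variable $Z=z+2M\in S_1$.

\medskip\noindent\textsf{(C1) and (C2).} The map $\chi_1$ is injective because $\Psi$ is, and because $\chi$ is injective or equal to $E$. The inequalities follow from $a\ge19M$, $|p|\le q$ and $0\le t\le q$. The equality $\chi_1(0)=g^{t_1}(1)$ follows from \eqref{eq:orbit}, and (C2) follows from \eqref{eq:rel}.

\medskip\noindent\textsf{(C3).} Let $Z\in S_1$ with $\Im Z>\eta$, and let $x_0,\ldots,x_{a+1}$ be the orbit of Proposition~\ref{prop:fatou}(b). Since $q_1\le(a+1)q$, the point $g^i(\chi(x_0))$ is defined for $i\le q_1$. Suppose that it equals $\chi(\psi(Y))$, with $Y\in S_1$. By \eqref{eq:top} and Lemma~\ref{lem:visits}, $\psi(Y)=x_k+l$ and $i=kq+lp$. We distinguish three cases and use the injectivity of $\Psi$.
\begin{itemize}
\item If $Z+k\in\Sigma$, then $Y=Z+k$ and $l=0$. So $i=kp_1$.
\item If $F_1(Z)+k-a\in\Sigma$, then $Y=F_1(Z)+k-a$ and $l=-1$. So $i=q_1+(k-a)p_1$.
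\item Otherwise, let $k+n$ be the first index after $k$ for which the point $Y'=F_1(Z)+k+n-a$ belongs to $\Sigma$. Then $n\le2K+4$ and $\Re Y'\le K+1$. Iterating $n$ times gives $\Psi(Y+n)=\Psi(Y')$. This is impossible, since $\Re Y>M$.
\end{itemize}
This proves the direct implication.

For the converse, the first alternative is (C2). For the second, let $Y=F_1(Z)+l\in S_1$ with $l\le0$, and let $k=a+l$. Then $x_k=\psi(Y)+1$, and $x_{k-1}=\psi(Y-1)+1$ belongs to $S^+$. We have $g^{q-p}(\chi(x_{k-1}))=\chi(x_k-1)$. Indeed this follows from (C3) if $p\ge0$, and from \eqref{eq:rel} and (C2) if $p<0$. Hence $g^{kq-p}(\chi(x_0))=\chi(\psi(Y))$, and $kq-p=q_1+lp_1$.

\medskip\noindent\textsf{(C4).} Let $n=a-M/2+1$, so that $m_1=q_1-Mp_1/2\le nq$. The points $M/4+k$, $0\le k\le n$, lie in $\Sigma$. Put $y_k=\psi(M/4+k)$ and $i_0=t+Mq/4$. By \eqref{eq:orbit}, $g^{i_0}(1)=\chi(y_0)$, and $y_0\in S^+$ by \eqref{eq:top}. Suppose that $g^i(1)=\chi(\psi(Y))$, with $0\le i<m_1$ and $Y\in S_1$.

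If $i\ge i_0$, apply Lemma~\ref{lem:visits} to the orbit $(y_k)$ and the point $\psi(Y)$. It gives $\Psi(Y)=\Psi(M/4+k)$ for some $k$, so $Y$ is an integer.

If $i<i_0$, then $g^{i_0-i}(\chi(\psi(Y)))=\chi(y_0)$ with $i_0-i\le(M/4+1)q$. Apply the lemma to the orbit $\psi(Y+k)$, $0\le k\le M/4+1$, and the point $y_0$. It gives $Y+k=M/4$ for some $k\ge0$, which is impossible.

Finally, if $g^i(1)=1$ with $0\le i<m_1$, then $g^i$ fixes $\chi(y_0)$. The lemma gives $y_0=y_k+l$ and $i=kq+lp$. Hence $k=l=0$ and $i=0$.
\end{proof}

\subsection{Conclusion}

Fix $r\in[r_0,1[$. Let $\cA_D(M)$ be the union of $\cF_{D,1}$ and of the set of maps of $\cF_{D,r}$ that have a chart of size $M$ in some seed of type $D$. It satisfies point (1) of the Main Theorem. We claim that for some $M$, points (2) and (3) hold for all $D$, with
\[\cA_D=\cA_D(M),\qquad\alpha_*=\min\big(\alpha_0,\,1/(20M)\big).\]

If not, there are counterexamples $(D_j,f_j)$ with $M_j\to\infty$. Replacing $f_j$ by its mirror image if necessary, we may assume $\alpha(f_j)>0$. After restricting and extracting, $f_j\to f$ as in Lemma~\ref{lem:compact}, and Proposition~\ref{prop:chart} applies with seeds $g_j$ of type $D_j$. So $\cR f_j$ has a chart of size $M_j$ in $g_j$ for $j$ large. It remains to show that $\cR f_j$ extends to a map of $\cF_{D_j,r}$.

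By Proposition~\ref{prop:limit}, $f$ is the germ of a seed $\wh f$, under which $1$ has the same orbit as under $f$. This seed is non-linear and tangent to the identity. By Theorem~\ref{thm:univ}, $\cR_0\wh f\in\cF_{d,1}$ for some $d$. Extract again so that the multipliers of $\cR f_j$ converge to some $\lambda$. By Proposition~\ref{prop:fatou}(c), the germs $\cR f_j$ converge near $0$ to the map $w\mapsto\cR_0\wh f(\lambda w)$. This map belongs to $\cF_{d,1}$, and we write it $\cH_d\circ\phi^{-1}$.

Apply Proposition~\ref{prop:limit} a second time, to the germs $\cR f_j$ and their charts. Their continuations converge to $\cH_d\circ\phi^{-1}$ on compact subsets of $\phi(\D)$. Moreover there are $d_j\in D_j$ with $d_j\to d$, so that $\cH_{d_j}\to\cH_d$.

Let $r<r'<1$. Near each point of $\ov B(0,r')$ we solve the equation
\[\cR f_j\circ\phi_j=\cH_{d_j}\]
with $\phi_j\to\phi$. At a regular point of $\cH_d$ we use the inverse function theorem. At a critical point, $d$ is finite and $d_j=d$ for $j$ large, and we take $\phi_j=\xi_j\circ\xi^{-1}\circ\phi$, with $\xi_j$ and $\xi$ given by Proposition~\ref{prop:limit}(2).

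Cover $\ov B(0,r')$ by finitely many disks carrying such solutions. Near a regular point the solution close to $\phi$ is unique, so they agree on the overlaps for $j$ large. We obtain maps $\phi_j$ on $B(0,r')$, which fix $0$ and converge to $\phi$. They are univalent on $B(0,r)$ for $j$ large. Thus $\cR f_j$ extends to the map $\cH_{d_j}\circ\phi_j^{-1}\in\cF_{d_j,r}$, which therefore belongs to $\cA_{D_j}(M_j)$. This contradiction proves the Main Theorem.\qed

\section{Compact structures in infinite degree}

We prove Theorem~\ref{thm:neg}. The idea is that a compact piece of $\cH_\infty$ has a hole around the asymptotic value, and that renormalization enlarges this hole.

For a map $f$ vanishing only at $0$, consider the paths $\gamma$ in $\dom f\setminus\{0\}$ that are not closed but whose image $f\circ\gamma$ is closed. Let $\sys f$ be the infimum of the lengths of these images for the metric $|dw|/(2\pi|w|)$. It is unchanged when $f$ is composed with linear maps. If $f_2$ has at least the structure of $f_1$, then $\sys f_2\le\sys f_1$.

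\begin{lemma}\label{lem:sys}
Let $\wh f\in\cF_{d,1}$ be tangent to the identity, and let $f$ be its restriction to an open neighborhood of $0$. If $\sys\cR_0f<1/10$, then $\sys f\le\frac23\sys\cR_0f$.
\end{lemma}

\begin{proof}
We use the normalized Fatou coordinates and horn map $h$ of $\wh f$, which extend those of $f$. Let $\gamma$ be a non-closed path in $\dom\cR_0f\setminus\{0\}$ whose image is a loop of length $\ell<1/10$. Lift it by $E$ to a path $\wt\gamma$. Then $h\circ\wt\gamma$ is a loop of Euclidean length $\ell$. Since $h$ is a covering over $\C\setminus\Z$ on the upper component of its domain, every disk containing this loop contains an integer. After translating $\wt\gamma$, the loop lies in $\ov B(0,\ell)$.

The paths $\gamma_n=\Psi_\rep(\wt\gamma+n)$, $n\in\Z$, lie in $\dom f$, and $f\circ\gamma_n=\gamma_{n+1}$. Let $V_n$ be the component of $\Phi_\at^{-1}(B(n,1))$ containing $\gamma_n$. It is a component of $\wh f^{-1}(V_{n+1})$. It does not contain $0$, and it can contain $1$ only if $n=0$. For $n$ large, $\Phi_\at$ maps $V_n$ conformally onto $B(n,1)$. By descending induction, every $V_n$ is simply connected, and $\wh f:V_n\to V_{n+1}$ is conformal for $n\ne-1$.

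So $\Phi_\at:V_0\to\D$ is conformal and $\gamma_0$ is closed. If $\gamma_{-1}$ were closed, all the $\gamma_n$ would be closed. This is impossible, because $\Psi_\rep$ is injective on a left half plane. Hence $\sys f$ is at most the length of $\gamma_0$.

The inverse $\Theta:\D\to V_0$ of $\Phi_\at$ is univalent and omits $0$. By Koebe's theorem, $|\Theta'/\Theta|\le4/(1-|Z|^2)$. The length of $\gamma_0$ is therefore at most $4\ell/(2\pi(1-\ell^2))\le2\ell/3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:neg}]
The map $\cH_\infty$ has a logarithmic tract over $1$, so arbitrarily small circles around $1$ have non-closed lifts. Choose $r_1$ such that $B(0,r_1)$ contains such a lift of a circle of length less than $1/10$. For $d$ large, this circle has a nearby non-closed lift by $\cH_d$. So $\sys f<1/10$.

For $d=\infty$, and hence for $d$ large, $\cH_d$ has no critical point on the compact set $\ov V$. All short enough loops then have closed lifts from points of $\ov V$, so $\sys f>0$.

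If some normalization of $\cR_0f$ had at least the structure of $f$, we would have $\sys\cR_0f\le\sys f<1/10$. Lemma~\ref{lem:sys} would give $\sys f\le\frac23\sys f$, a contradiction.
\end{proof}

\end{document}
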